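\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{On the continuity of the integrated density of states of random elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the integrated density of states is continuous, at all energies and in all dimensions, for divergence form operators describing random checkerboards, Poisson--Voronoi composites and Poisson inclusions with ordered phases. The systems of elasticity and of Maxwell are included. For a large class of random media with merely measurable coefficients, we show that jumps occur exactly at the energies of compactly supported eigenfunctions. Both results follow from an abstract inequality and require no quantitative unique continuation.
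\end{abstract}

\section{Introduction and Results}

Waves in a disordered composite are governed by operators such as
$$H=-\Div A\nabla \qquad\text{or}\qquad H=\curl A\curl ,$$
where $A$ is a stationary random matrix field. The integrated density of states $N(E)$ counts the states per unit volume with energy at most $E$. It jumps at $E$ precisely when this fixed number is an eigenvalue of $H$ with positive probability. We study the question of whether this can happen.

For Schr\"odinger operators on the lattice it cannot \cite{CS,DS}. For Schr\"odinger operators on $\R^d$ the question is Problem 14 in Simon's list \cite{Simon}, and Bourgain and Klein \cite{BKl} proved continuity for $d\le 3$. Much less is known when the disorder sits in the principal part. To our knowledge, continuity of $N$ has been open even for the three-dimensional checkerboard in which each cube independently receives one of two conductivities.

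We settle this problem for media that contain independent monotone randomness, however weak and however singularly distributed. The main tool is an inequality for general random operators, stated in Subsection \ref{sec:general}. Its consequences for elliptic operators are given in Subsection \ref{sec:appl}, where we also compare them with earlier work.

The idea of the proof is as follows. If $N$ jumps at $E$, then $E$ is also an eigenvalue of the operators obtained from $H$ by changing the medium at a single site. We use their eigenfunctions as trial functions for $H$. The resulting matrix has a large trace, and its symmetry forces its Hilbert--Schmidt norm to be moderate. An estimate of Birman--Schwinger type then produces a fixed density of states in every punctured neighbourhood of $E$, which is impossible.

\subsection{An inequality for general operators}\label{sec:general}

Let $\Xi$ be a probability space with a measure preserving action of $\Z^d$. Let
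$$\Omega=\Xi\times\{0,1\}^{\Z^d},\qquad \omega=(\xi,\sigma),$$
where the $\sigma_x$, $x\in\Z^d$, are fair coins, independent of each other and of $\xi$, on which $\Z^d$ acts by shifts. We write $\omega^x$ for the point obtained from $\omega$ by flipping $\sigma_x$. The map $\omega\mapsto\omega^x$ preserves the measure.

Let $\mathfrak h$ and $\mathfrak k$ be separable Hilbert spaces. We consider selfadjoint operators $H_\omega\ge 1$ in $\ell^2(\Z^d;\mathfrak h)$ whose forms $h_\omega$ have a common domain $\mathcal Q$, and linear maps
$$B:\mathcal Q\to\ell^2(\Z^d;\mathfrak k),\qquad Bu=(B_xu)_{x\in\Z^d},$$
which depend on $\xi$ but not on $\sigma$. We suppose that $H^{-1}$ and $BH^{-1/2}$ are covariant, and denote the trace per unit volume by $\tau$ (see Subsection \ref{sec:trace}). The density of states measure and its distribution function are
$$\nu(I)=\tau(1_I(H)),\qquad N(E)=\nu((-\infty,E]).$$
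We make three assumptions.
\begin{itemize}
\item[(H1)] For all $\omega$, $x$ and $u,v\in\mathcal Q$,
$$h_\omega(u,v)-h_{\omega^x}(u,v)=(2\sigma_x-1)\langle B_xu,B_xv\rangle .$$
\item[(H2)] There are $K>0$ and $0<\kappa<1$ such that, for all $\omega$ and $u\in\mathcal Q$,
$$\|Bu\|^2\le K\,h_\omega[u],\qquad \sum_x\sigma_x\|B_xu\|^2\le\kappa\, h_\omega[u].$$
\item[(H3)] $N(E)<\infty$ for all $E$.
\end{itemize}
Here $h[u]=h(u,u)$, and forms and inner products are linear in the second argument.

\begin{theorem}\label{thm:general}
Assume (H1)--(H3) and let $E\ge1$. Let $S\subset\Z^d$ be a stationary random set, independent of $\omega$, with density $\delta=\Prob(0\in S)$. Let $P_S$ be the orthogonal projection onto
$$F_S=\{\psi\in\ker(H_\omega-E):\ B_x\psi=0\text{ for all }x\in S\}.$$
Then, for every $\eta>0$,
\begin{equation}\label{eq:main}
\nu(\{E\})-\tau(P_S)\le\frac{8}{(1-\kappa)^2}\,\nu\big(\{\lambda:0<|\lambda-E|<\eta\}\big)+\frac{8C_E}{1-\kappa}\,\frac{\delta}{\eta},
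\end{equation}
where
\begin{equation}\label{eq:const}
E_*=\frac{1+\kappa}{1-\kappa}\,E,\qquad C_E=KE_*N(E_*).
\end{equation}
\end{theorem}

The proof occupies Section \ref{sec:proof}. The measure of a punctured neighbourhood of $E$ tends to zero with its radius, so the choice $\eta=\sqrt\delta$ gives the following.

\begin{corollary}\label{cor:general}
If $S_1,S_2,\dots$ are sets as in Theorem \ref{thm:general} whose densities tend to zero, then $\tau(P_{S_j})\to\nu(\{E\})$.
\end{corollary}

If the $B_x$ have rank at most $r$, the corollary is a dimension count, because the left side of (\ref{eq:main}) is then at most $r\delta$. For differential operators, however, $B_x\psi=0$ amounts to infinitely many linear conditions. The corollary says that almost all of the eigenspace nevertheless satisfies them on any sparse set of sites.

\subsection{Applications to elliptic operators}\label{sec:appl}

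Let $d\ge2$ and let $\D=\sum_{j=1}^dD_j\partial_j$, where the $D_j$ are constant $l\times k$ matrices such that $\sum_jp_jD_j$ is injective for every $p\in\R^d\setminus\{0\}$. The main examples are the gradient, for acoustics, and the symmetric gradient, for elasticity. Given a bounded, uniformly positive field $A$ of Hermitian $l\times l$ matrices, let $H=\D^*A\D$ be the operator in $L^2(\R^d;\C^k)$ defined by the form
$$\int_{\R^d}\langle\D u,A\,\D u\rangle\,dy,\qquad u\in H^1(\R^d;\C^k).$$
If $A$ is random and $\Z^d$-stationary, and $\chi$ is the indicator of $[0,1)^d$, the integrated density of states is
$$N(E)=\Ex\,\tr\big(\chi\,1_{(-\infty,E]}(H)\,\chi\big).$$

We say that $A$ has a \emph{Bernoulli component} if it can be realized as
\begin{equation}\label{eq:bern}
A=A^0+\sum_{x\in\Z^d}\sigma_xW_x,\qquad W_x\ge0,\qquad a_-\le A^0\le A^0+\sum_xW_x\le a_+ ,
\end{equation}
with constants $0<a_-<a_+$. Here $A^0$ and $W_x$ are measurable matrix functions of $(\xi,y)\in\Xi\times\R^d$. Shifting $\xi$ by $z\in\Z^d$ turns $A^0$ into $A^0(\cdot+z)$ and $W_x$ into $W_{x+z}(\cdot+z)$. We assume no mixing, and not even ergodicity, of $\xi$.

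The results below are proved in Section \ref{sec:elliptic}. The first needs no regularity of the coefficients.

\begin{theorem}\label{thm:compact}
Let $A$ be given by (\ref{eq:bern}). Suppose that $W_x$ vanishes outside $x+[-r,r]^d$ for some fixed $r$, and that $\sum_xW_x$ is positive definite almost everywhere. Then for each $E\in\R$, almost surely, $\ker(H-E)$ is the closed span of its compactly supported elements. In particular, $N$ is discontinuous at $E$ if and only if, with positive probability, $H$ has a compactly supported eigenfunction with eigenvalue $E$.
\end{theorem}

We say that $H$ has the \emph{unique continuation property} if none of its eigenfunctions vanishes on a nonempty open set. Under this qualitative assumption the $W_x$ need not cover space.

\begin{theorem}\label{thm:cont}
Let $A$ be given by (\ref{eq:bern}). Suppose that, almost surely, $H$ has the unique continuation property and some $W_x$ is positive definite almost everywhere on some ball. Then $N$ is continuous on $\R$.
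\end{theorem}

The following standard models are covered.
\begin{itemize}
\item[(a)] \emph{Checkerboards and Voronoi composites.} Space is tiled by unit cubes or by Poisson--Voronoi cells, and $A=a_C$ on the cell $C$. Given the tiling, the matrices $a_C$ are independent with a fixed common law, and $a_-\le a_C\le a_+$. The difference of two independent copies of $a_C$ is positive definite with positive probability. For scalar $a_C$ this only means that $a_C$ is not deterministic.
\item[(b)] \emph{Poisson inclusions.} $A=a_1$ on the union of the balls of radius $r$ around the points of a homogeneous Poisson process, and $A=a_0$ elsewhere. The matrices $a_0,a_1$ are positive definite, and $a_1-a_0$ is positive or negative definite.
\item[(c)] \emph{Alloys.} $\D=\nabla$ and $A=A^{\rm bg}+\sum_xq_xU(\cdot-x)$, with real symmetric Lipschitz fields $A^{\rm bg}$ and $U$. The background $A^{\rm bg}$ is stationary, bounded and uniformly positive. The profile $U\ge0$ has compact support and is positive definite at some point. The $q_x\ge0$ are bounded, i.i.d., not deterministic, and independent of $A^{\rm bg}$.
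\end{itemize}

\begin{corollary}\label{cor:models}
In the models (a), (b) and (c), $N$ is continuous on $\R$ in every dimension $d\ge2$. The same holds for the Maxwell operator $\curl A\curl$ on the divergence free fields in $L^2(\R^3;\C^3)$, with $A$ as in (a) or (b).
\end{corollary}

The usual route to continuity of $N$ is a Wegner estimate. For alloy type Schr\"odinger operators it succeeds when the single site law has no atoms \cite{CHK}. Wegner estimates for acoustic and Maxwell operators go back to Figotin and Klein \cite{FK1,FK2}, and more recent ones for divergence form operators are due to Dicke and Veseli\'c \cite{DV} and Dicke \cite{Dicke}. They rely on regularity of the single site law and do not apply to a law with two values.

For Bernoulli potentials, Bourgain and Kenig \cite{BKe} combined monotonicity in the individual coins with quantitative unique continuation. Germinet and Klein \cite{GK} obtained log-H\"older continuity of $N$ in the region of localization in this way. The argument of \cite{BKl} rests on the same input, a lower bound of the form $\exp(-CR^{4/3}\log R)$ for solutions at distance $R$. With a variable Lipschitz principal part, chains of three-ball inequalities give only doubly exponential bounds, and for rough coefficients unique continuation fails altogether. Our proof also uses monotonicity in the coins, but needs no such bound.

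For periodic coefficients, continuity of $N$ is the problem of flat bands; see the survey \cite{Kuchment} for the difficulties caused by a variable principal part when $d\ge3$. The recent preprint \cite{generic} excludes flat bands for generic periodic coefficients. Corollary \ref{cor:models} has no exceptional values of the contrast or of the volume fraction.

Theorem \ref{thm:compact} is a continuum counterpart of results for discrete operators of finite range by Klassert, Lenz and Stollmann \cite{KLS}, Veseli\'c \cite{Ves}, and Lenz and Veseli\'c \cite{LV}. We follow their idea of making eigenfunctions vanish on the boundaries of large boxes. Their dimension count is replaced by Corollary \ref{cor:general}.

\begin{rem}
Unique continuation cannot be dropped from Theorem \ref{thm:cont}. For $d\ge3$, Filonov \cite{Fil} constructed a bounded, uniformly positive $A$ for which $-\Div A\nabla$ has a compactly supported eigenfunction. Rescale so that its support lies in $(0,1)^d$, let $A^0$ be the periodic extension of $A$ from this cube, and let $W_x$ be the identity matrix on $x+[0,1)^d$ and zero elsewhere. The eigenfunction survives whenever $\sigma_0=0$, so $N$ has a jump.

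We obtain no modulus of continuity. We also do not treat disorder without a monotone component, such as a checkerboard of two anisotropic phases whose difference is indefinite.
\end{rem}

\section{Preliminaries}

We recall the trace per unit volume and the two unique continuation statements that we need. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$.

\subsection{Covariant operators and their trace}\label{sec:trace}

Let $\vartheta$ be a measure preserving action of $\Z^d$ on a probability space. A weakly measurable, uniformly bounded family of operators $T(\omega):\ell^2(\Z^d;\mathfrak h_1)\to\ell^2(\Z^d;\mathfrak h_2)$ is \emph{covariant} if its blocks satisfy
$$T_{xy}(\vartheta_z\omega)=T_{x+z,y+z}(\omega).$$
Covariance is preserved by sums, products, adjoints, bounded strong limits and the bounded Borel functional calculus. For covariant $T\ge0$ one sets
$$\tau(T)=\Ex\,\tr T_{00}\in[0,\infty].$$
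The following facts are standard, see e.g.\ \cite{LPV}.

\begin{lemma}\label{lem:trace}
Let $T$ be covariant.
\begin{itemize}
\item[(i)] $\tau(T^*T)=\tau(TT^*)$, and this number vanishes only if $T=0$ almost surely.
\item[(ii)] The projections onto $(\ker T)^\perp$ and $\overline{\ran T}$ have the same trace $\tau$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Ex\|T_{xy}\|_2^2$ depends only on $x-y$,
$$\tau(T^*T)=\sum_x\Ex\|T_{x0}\|_2^2=\sum_x\Ex\|T_{0,-x}\|_2^2=\tau(TT^*),$$
and all blocks vanish almost surely if this sum is zero. For (ii), apply (i) to the partial isometry in the polar decomposition of $T$. It is covariant, being the strong limit of $T(T^*T+\alpha)^{-1/2}$ as $\alpha\downarrow0$.
\end{proof}

\subsection{Unique continuation}

If $A$ is real symmetric, Lipschitz and uniformly positive, then a solution of $-\Div A\nabla u=Eu$ in $\R^d$ which vanishes on a nonempty open set is zero. This is a theorem of Aronszajn, Krzywicki and Szarski \cite{AKS}. For piecewise constant coefficients we use the classical analyticity argument, which also covers systems.

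\begin{lemma}\label{lem:ucp}
Suppose that for every open ball $O\subset\R^d$ there are finitely many hyperplanes and spheres such that $A$ is constant on each component of their complement in $O$. Then $\D^*A\D$ has the unique continuation property.
\end{lemma}

\begin{proof}
Let $\D^*A\D u=Eu$, and let $O$ be a ball containing a nonempty open set on which $u=0$. For a constant matrix $a>0$ the system $\D^*a\D-E$ is elliptic, so its solutions are real analytic.

Let $\Sigma$ be the set of points lying on two distinct hypersurfaces of the finite family. It is a finite union of closed submanifolds of codimension at least two, so $O\setminus\Sigma$ is connected. The set $O'$ of points of $O\setminus\Sigma$ near which $u$ vanishes is open and nonempty.

Let $y\in O\setminus\Sigma$ lie in the closure of $O'$. A small ball around $y$ is divided into at most two connected open pieces, on each of which $A$ is constant. One piece meets $O'$, and $u$ vanishes on it by analyticity. If there is a second piece, with $A=a$ there, then $A\D u=a\D u$ almost everywhere in the small ball. So $u$ is analytic in the whole small ball and vanishes there. Hence $O'=O\setminus\Sigma$. Since $O$ can be arbitrarily large, $u=0$.
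\end{proof}

\section{Proof of the inequality for general operators}\label{sec:proof}

We enlarge the probability space so that it carries $S$. Flipping a coin changes neither $S$ nor $B$. Let $P=1_{\{E\}}(H)$ and, for $\alpha>0$, define the covariant operators
\begin{equation}\label{eq:Pi}
L=1_SBP,\qquad \Phi=L^*(LL^*+\alpha)^{-1},\qquad \Pi=L\Phi=\frac{LL^*}{LL^*+\alpha}.
\end{equation}
Here $L$ is bounded by (H2). We have $0\le\Pi\le1$, and Lemma \ref{lem:trace}(ii) gives $\tau(\Pi)\le\tau(P)<\infty$. Theorem \ref{thm:general} will follow from a bound that is uniform in $\alpha$.

\begin{lemma}\label{lem:main}
For all $\alpha,\eta>0$, the trace $\tau(\Pi)$ does not exceed the right side of (\ref{eq:main}).
\end{lemma}

\subsection{Proof of Lemma \ref{lem:main}}

Fix an integer $n\ge1$ and a value $s\in\{0,1\}$, and put $\eps=2s-1$. We work with the sites of $S$ at which the coin shows $s$.

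\subsubsection{The trial functions $\psi_i$}

For $x\in\Z^d$ consider the diagonal block of $\Pi$ in the configuration flipped at $x$,
$$G_x(\omega)=\Pi_{xx}(\omega^x).$$
It satisfies $0\le G_x\le1$ and vanishes for $x\notin S$. Since flips preserve the measure,
\begin{equation}\label{eq:G}
\Ex\,\tr G_0=\tau(\Pi).
\end{equation}
In particular, all $G_x$ are almost surely of trace class.

We use indices $i=(x,m)\in\Z^d\times\{1,\dots,n\}$. If $x\in S$ and $\sigma_x=s$, let $a_i$ be the $m$-th largest positive eigenvalue of $G_x$, counted with multiplicity. Put $a_i=0$ if there is no such eigenvalue, and at all other sites. For the indices with $a_i>0$ choose eigenvectors $v_i\in\mathfrak k$ which are orthonormal at each site. We make a measurable choice at $x=0$ and transport it to the other sites by the shifts.

Let $e_i\in\ell^2(\Z^d;\mathfrak k)$ equal $v_i$ at $x$ and zero elsewhere. These vectors are orthonormal and supported in $S$. Define
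$$\psi_i=a_i^{-1/2}\,\Phi(\omega^x)e_i .$$
When $a_i=0$ we put $e_i=0$ and $\psi_i=0$.

Since $\ran\Phi\subset\ran P$, we have $\psi_i\in\ker(H_{\omega^x}-E)$. For $a_i>0$ we also have $1_SB\psi_i=a_i^{-1/2}\Pi(\omega^x)e_i$. Together with the identity $\Pi^2+\alpha\Phi^*\Phi=\Pi$, this gives
\begin{equation}\label{eq:psi}
B_x\psi_i=a_i^{1/2}v_i,\qquad \|1_SB\psi_i\|^2+\alpha\|\psi_i\|^2=1\qquad(a_i>0).
\end{equation}
Introduce the Hermitian form
$$q(u,v)=\eps\big(h_\omega(u,v)-E\langle u,v\rangle\big).$$
By (H1) and the eigenvalue equation in the configuration $\omega^x$, we have $q(\varphi,\psi_i)=\langle B_x\varphi,B_x\psi_i\rangle$. Therefore, for every $i$,
\begin{equation}\label{eq:source}
q(\varphi,\psi_i)=a_i^{1/2}\langle B\varphi,e_i\rangle,\qquad\varphi\in\mathcal Q .
\end{equation}

\subsubsection{The matrix $\Gamma$}

Let $\Gamma_{ji}=q(\psi_j,\psi_i)$. For a finite cube $\Lambda\subset\Z^d$, a subscript $\Lambda$ denotes the restriction of a matrix to the indices in $\Lambda\times\{1,\dots,n\}$.

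\begin{lemma}\label{lem:HS}
We have $\Gamma_{ii}=a_i$ and $\|\Gamma_\Lambda\|_2^2\le2\tr\Gamma_\Lambda$.
\end{lemma}

\begin{proof}
By (\ref{eq:source}), $\Gamma_{ji}=a_i^{1/2}\langle 1_SB\psi_j,e_i\rangle$. The first claim follows from (\ref{eq:psi}). For fixed $j$, Bessel's inequality and (\ref{eq:psi}) give
$$\sum_{i:\,a_i\le a_j}|\Gamma_{ji}|^2\le a_j\,\|1_SB\psi_j\|^2\le a_j .$$
Since $\Gamma$ is Hermitian, the pairs with $a_i\le a_j$ account for at least half of $\|\Gamma_\Lambda\|_2^2$. Summing over $j$ proves the second claim.
\end{proof}

Next we bound $\Gamma_\Lambda$ from above. Define the covariant contraction
$$J:\ell^2(\Z^d;\C^n)\to\ell^2(\Z^d;\mathfrak k),\qquad Jc=\sum_ic_i\,a_i^{1/2}e_i ,$$
and the spectral projections
$$R=1_{\{\lambda:\ 0<\eps(\lambda-E)<\eta\}}(H_\omega),\qquad R_*=1_{(-\infty,E_*]}(H_\omega).$$
The operators $BR$ and $BR_*$ are bounded and covariant. Put
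$$X_{ji}=\langle\psi_j,\psi_i\rangle,\qquad Y=J^*(BR)(BR)^*J,\qquad Z=J^*(BR_*)(BR_*)^*J .$$

\begin{lemma}\label{lem:upper}
For $0<\gamma<\eta$,
\begin{equation}\label{eq:upper}
\Gamma_\Lambda\le\gamma X_\Lambda+\gamma^{-1}Y_\Lambda+\eta^{-1}Z_\Lambda+\frac{1+\kappa}{2}\,(J^*J)_\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $c$ be supported in $\Lambda$, and put $u=\sum_ic_i\psi_i$ and $f=Jc$. Then $\langle c,\Gamma_\Lambda c\rangle=q[u]$, and (\ref{eq:source}) becomes
\begin{equation}\label{eq:uf}
q(\varphi,u)=\langle B\varphi,f\rangle,\qquad\varphi\in\mathcal Q .
\end{equation}
Taking $\varphi$ in the range of $R$ or of $R_*$, we obtain
\begin{equation}\label{eq:Ru}
\eps(H-E)Ru=(BR)^*f,\qquad \eps(H-E)R_*u=(BR_*)^*f .
\end{equation}
Write $u=u_0+u_1+u_2+u_3$, where the summands are the spectral components of $u$ on the sets
\begin{align*}
I_0&=\{\eps(\lambda-E)\le\gamma\}, & I_2&=\{\eps(\lambda-E)\ge\eta,\ \lambda\le E_*\},\\
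I_1&=\{\gamma<\eps(\lambda-E)<\eta\}, & I_3&=\{\eps(\lambda-E)\ge\eta,\ \lambda>E_*\}.
\end{align*}
Then $q[u]=q[u_0]+\dots+q[u_3]$. The spectral theorem and (\ref{eq:Ru}) give
$$q[u_0]\le\gamma\|u\|^2,\qquad q[u_1]\le\gamma^{-1}\|(BR)^*f\|^2,\qquad q[u_2]\le\eta^{-1}\|(BR_*)^*f\|^2 .$$

If $s=0$, then $I_3$ is empty. If $s=1$, then $f$ is supported on sites with $\sigma_x=1$, so (\ref{eq:uf}) and (H2) yield
$$0\le q[u_3]=q(u_3,u)=\langle Bu_3,f\rangle\le\big(\kappa\,h_\omega[u_3]\big)^{1/2}\|f\| .$$
On $I_3$ we have $\lambda/(\lambda-E)\le E_*/(E_*-E)=(1+\kappa)/(2\kappa)$. Hence $\kappa\,h_\omega[u_3]\le\frac{1+\kappa}2\,q[u_3]$, and so $q[u_3]\le\frac{1+\kappa}2\|f\|^2$. The four estimates add up to (\ref{eq:upper}).
\end{proof}

\subsubsection{Back to the density of states}

Set
$$\mu_s=\Ex\sum_{m=1}^na_{(0,m)},\qquad \theta_s=\tau(R),\qquad\beta=\frac{1-\kappa}2 .$$
To remove the large term $\gamma^{-1}Y_\Lambda$ from (\ref{eq:upper}), let $Q$ be the projection in $\ell^2(\Z^d;\C^n)$ onto the kernel of $(BR)^*J$. The range of $(BR)^*J$ lies in that of $R$, so Lemma \ref{lem:trace}(ii) gives
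\begin{equation}\label{eq:Q}
YQ=0,\qquad\tau(1-Q)\le\theta_s .
\end{equation}

The matrix $Q_\Lambda$ satisfies $0\le Q_\Lambda\le1$. We split
$$\tr\Gamma_\Lambda=\tr\big(\Gamma_\Lambda(1-Q_\Lambda)\big)+\tr(\Gamma_\Lambda Q_\Lambda).$$
We estimate the first term by the Cauchy--Schwarz inequality and Lemma \ref{lem:HS}, and the second by Lemma \ref{lem:upper}. The matrices on the right side of (\ref{eq:upper}) are nonnegative, and $\tr(J^*J)_\Lambda=\tr\Gamma_\Lambda$. It follows that
\begin{equation}\label{eq:finite}
\begin{split}
\beta\tr\Gamma_\Lambda\le{}&\big(2\tr\Gamma_\Lambda\cdot\tr(1-Q_\Lambda)\big)^{1/2}\\
&+\gamma\tr X_\Lambda+\gamma^{-1}\tr(Y_\Lambda Q_\Lambda)+\eta^{-1}\tr Z_\Lambda .
\end{split}
\end{equation}

We now take expectations. By stationarity, (\ref{eq:Q}) and (\ref{eq:psi}),
$$\Ex\tr\Gamma_\Lambda=\mu_s|\Lambda|,\qquad\Ex\tr(1-Q_\Lambda)\le\theta_s|\Lambda|,\qquad\tr X_\Lambda\le\frac n\alpha|\Lambda| .$$
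Since $a_i\le1$ and the $v_i$ at each site are orthonormal, $\tr Z_\Lambda\le\sum_{x\in S\cap\Lambda}\|B_xR_*\|_2^2$. The set $S$ is independent of $BR_*$, so Lemma \ref{lem:trace}(i) and (H2) give
$$\Ex\tr Z_\Lambda\le\delta|\Lambda|\,\tau\big((BR_*)(BR_*)^*\big)=\delta|\Lambda|\,\tau\big((BR_*)^*(BR_*)\big)\le\delta|\Lambda|\,C_E .$$
Finally,
$$\frac1{|\Lambda|}\,\Ex\tr(Y_\Lambda Q_\Lambda)=\sum_{z\in\Z^d}\frac{|\Lambda\cap(\Lambda-z)|}{|\Lambda|}\,\Ex\tr(Y_{0z}Q_{z0}).$$
We have $\sum_z\|Y_{0z}\|_2\|Q_{z0}\|_2\le n\|Y\|\le nK(E+\eta)$. By dominated convergence, the last display tends to $\Ex\tr(YQ)_{00}=0$ as the side of $\Lambda$ tends to infinity.

Take the expectation of (\ref{eq:finite}), using the Cauchy--Schwarz inequality for the square root, and divide by $|\Lambda|$. Letting first $|\Lambda|\to\infty$ and then $\gamma\to0$, we obtain
$$\beta\mu_s\le(2\mu_s\theta_s)^{1/2}+\frac{C_E\delta}\eta\le\frac\beta2\,\mu_s+\frac{\theta_s}\beta+\frac{C_E\delta}\eta .$$
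Since $\mu_s\le n$ is finite,
\begin{equation}\label{eq:mu}
\mu_s\le\frac{2\theta_s}{\beta^2}+\frac{2C_E\delta}{\beta\eta}.
\end{equation}
Add (\ref{eq:mu}) for $s=0$ and $s=1$. We have $\theta_0+\theta_1=\nu(\{0<|\lambda-E|<\eta\})$, and by (\ref{eq:G}), $\mu_0+\mu_1$ increases to $\tau(\Pi)$ as $n\to\infty$. This proves Lemma \ref{lem:main}.

\subsection{Proof of Theorem \ref{thm:general}}

As $\alpha\downarrow0$, the operator $\Pi$ increases strongly to the projection onto $\overline{\ran L}$. Since $\ker L=\ker P\oplus F_S$, the projection onto $(\ker L)^\perp$ is $P-P_S$. Monotone convergence and Lemma \ref{lem:trace}(ii) give
$$\lim_{\alpha\downarrow0}\tau(\Pi)=\tau(P-P_S)=\nu(\{E\})-\tau(P_S).$$
Now (\ref{eq:main}) follows from Lemma \ref{lem:main}.

\section{Proof of the results for elliptic operators}\label{sec:elliptic}

\subsection{Verification of the hypotheses}

Let $A$ be as in (\ref{eq:bern}) and $H=\D^*A\D$. Cutting $\R^d$ into unit cubes identifies $L^2(\R^d;\C^k)$ with $\ell^2(\Z^d;\mathfrak h)$, where $\mathfrak h=L^2([0,1)^d;\C^k)$. The two definitions of $N$ then agree. We take $\mathfrak k=L^2(\R^d;\C^l)$ and
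$$B_xu=\big(W_x^{1/2}\D u\big)(\cdot+x).$$

\begin{lemma}\label{lem:verify}
The operator $H+1$ and the map $B$ satisfy (H1)--(H3).
\end{lemma}

\begin{proof}
Covariance and (H1) are immediate from (\ref{eq:bern}). The pointwise inequalities
$$\sum_xW_x\le\frac{a_+}{a_-}A,\qquad\sum_x\sigma_xW_x\le A-a_-\le\Big(1-\frac{a_-}{a_+}\Big)A$$
give (H2).

For (H3), let $E>0$. The symbol of $\D$ is injective, so $\|\nabla u\|\le C\|\D u\|$ on $H^1(\R^d;\C^k)$. Hence $\|\nabla u\|^2\le C^2a_-^{-1}E\|u\|^2$ on the range of $1_{(-\infty,E]}(H)$. Divide each unit cube into $M^d$ congruent cubes, and let $Tu\in\ell^2(\Z^d;\C^{kM^d})$ list the means of $u$ over these small cubes. If $Tu=0$, Poincar\'e's inequality gives $\|u\|\le(\pi M)^{-1}\|\nabla u\|$. So for a large deterministic $M$, the covariant operator $T$ is injective on that range. Lemma \ref{lem:trace}(ii), applied to $T\,1_{(-\infty,E]}(H)$, yields $N(E)\le kM^d$.
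\end{proof}

After a shift of the energy, Corollary \ref{cor:general} thus applies to $H$. Since $H$ has no eigenvalues $E\le0$, we assume $E>0$ from now on. If $H\psi=E\psi$ and $O$ is open, the equation $E\psi=\D^*A\D\psi$ shows that
\begin{equation}\label{eq:vanish}
\D\psi=0\text{ on }O\quad\Longrightarrow\quad\psi=0\text{ on }O .
\end{equation}

\subsection{Proof of Theorem \ref{thm:compact}}

Let $P$ project onto $\ker(H-E)$, and let $P_c\le P$ project onto the closed span of the compactly supported elements of this space. If $\chi_t$ is the indicator of $\{|y|\le t\}$, then $P_c=\lim_{t\to\infty}\lim_{m\to\infty}(P\chi_tP)^m$ strongly. So $P_c$ is measurable, and it is covariant by its definition.

For a large integer $M$, choose $z$ uniformly in $\{0,\dots,M-1\}^d$, independently of $\omega$. Let $\Sigma$ be the union of the hyperplanes $\{y_j\in z_j+M\Z\}$, $1\le j\le d$, and put
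$$S=\{x\in\Z^d:\dist(x,\Sigma)\le r+1\},\qquad O=\{y\in\R^d:\dist(y,\Sigma)<1\}.$$
The set $S$ is stationary, and its density is at most $d(2r+3)/M$.

Let $\psi\in F_S$. Then $W_x\D\psi=0$ for $x\in S$, while $W_x$ vanishes on $O$ for $x\notin S$. Since $\sum_xW_x$ is positive definite almost everywhere, $\D\psi=0$ on $O$. By (\ref{eq:vanish}), $\psi=0$ on $O$.

For each of the open cubes $C$ that make up $\R^d\setminus\Sigma$, choose a real $\zeta\in C_0^\infty(C)$ equal to one near $C\setminus O$. Then $1_C\psi=\zeta\psi$ belongs to $H^1$. Both $\psi$ and $\D\psi$ vanish where $\nabla\zeta\ne0$, so for all $\varphi\in H^1$,
$$\langle\D\varphi,A\D(\zeta\psi)\rangle=\langle\D(\zeta\varphi),A\D\psi\rangle=E\langle\varphi,\zeta\psi\rangle .$$
Thus $\psi=\sum_C1_C\psi$ is an orthogonal sum of compactly supported elements of $\ker(H-E)$.

We have shown that $P_S\le P_c$. By Corollary \ref{cor:general},
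$$\tau(P-P_c)\le\tau(P-P_S)\to0\qquad(M\to\infty).$$
Lemma \ref{lem:trace}(i) gives $P=P_c$ almost surely. The jump of $N$ at $E$ therefore equals $\tau(P_c)$, which is positive exactly when $P_c\ne0$ with positive probability.

\subsection{Proof of Theorem \ref{thm:cont}}

Call $x$ \emph{active} if $W_x$ is positive definite almost everywhere on some ball. The set of active sites is stationary and almost surely nonempty. By Poincar\'e recurrence it is almost surely infinite.

Let $S$ contain each site with probability $\delta>0$, independently of the other sites and of $\omega$. Almost surely $S$ contains an active site. Every $\psi\in F_S$ then satisfies $\D\psi=0$ on a ball. By (\ref{eq:vanish}) and unique continuation, $\psi=0$. Hence $\tau(P_S)=0$ for every $\delta>0$, and Corollary \ref{cor:general} shows that $N$ has no jump at $E$.

\subsection{Proof of Corollary \ref{cor:models}}

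Unique continuation holds almost surely in (a) and (b) by Lemma \ref{lem:ucp}, and in (c) by \cite{AKS}. Since $N$ depends only on the law of $A$, it remains to realize each model in the form (\ref{eq:bern}) with active sites. Extracting fair coins from a random variable is a familiar device, used for random operators in \cite{AGKW}.

\medskip\noindent\emph{Model (a).} Attach to each cell two independent copies $a_C,a_C'$. Regard the centres of the cubes, or the Poisson points, as the nuclei of the cells. Assign the cell $C$ to the site $x$ if its nucleus is the only one in $x+[0,1)^d$ and $a_C-a_C'$ is positive or negative definite. In that case let $A^0$ be the smaller of the two matrices on $C$, and put $W_x=|a_C-a_C'|\,1_C$. On all other cells let $A^0=a_C$, and at all other sites let $W_x=0$.

On an assigned cell the coin selects $a_C$ or $a_C'$ with equal probability, and the rule of assignment is symmetric in the two copies. So, given the tiling, the values of $A$ on the cells are independent and have the prescribed law. Almost surely some cell is assigned, and its site is active.

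\medskip\noindent\emph{Model (b).} Let $\rho>0$ be the intensity. Take independent Poisson processes $\mathcal X$ and $\mathcal X'$ with intensities $\rho/2$ and $\rho$. Keeping all of $\mathcal X$, and each point of $\mathcal X'$ independently with probability $1/2$, gives a Poisson process of intensity $\rho$.

Call $p\in\mathcal X'$ isolated if no other point of $\mathcal X\cup\mathcal X'$ lies within distance $2r+\sqrt d$. Each cube $x+[0,1)^d$ contains at most one isolated point $p$, and the ball around $p$ meets no other ball. We let $\sigma_x$ decide whether $p$ is kept, with $\sigma_x=1$ corresponding to the larger of $a_0,a_1$ on that ball. The decisions for the non-isolated points are included in $\xi$. This gives (\ref{eq:bern}) with $W_x=|a_1-a_0|\,1_{\{|y-p|<r\}}$, and with $W_x=0$ if the cube contains no isolated point. Isolated points exist almost surely.

\medskip\noindent\emph{Model (c).} Take an independent copy $(q_x')$ of $(q_x)$ and put
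$$A^0=A^{\rm bg}+\sum_x\min(q_x,q_x')\,U(\cdot-x),\qquad W_x=|q_x-q_x'|\,U(\cdot-x).$$
Almost surely $q_x\ne q_x'$ for some $x$, and such a site is active.

\medskip\noindent\emph{The Maxwell operator.} Let $\D u=(\curl u,\Div u)$, which has an injective symbol. Replace $A$ and $A^0$ by $A\oplus1$ and $A^0\oplus1$, and $W_x$ by $W_x\oplus0$. Lemmas \ref{lem:ucp} and \ref{lem:verify} apply to the resulting operator $H$. The Helmholtz decomposition splits $H$ into the Maxwell operator and the operator $-\Delta$ on gradient fields, which has no eigenvalues. So $H$ and the Maxwell operator have the same eigenfunctions, and these are divergence free.

If $x$ is active for the original $3\times3$ field and $\psi$ is an eigenfunction with $B_x\psi=0$, then $\curl\psi=0$ on a ball, and hence $\D\psi=0$ there. This implication is all that the proof of Theorem \ref{thm:cont} needs from an active site. Thus the integrated density of states of the Maxwell operator has no jumps, which completes the proof.

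\end{document}
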